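\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Pih}{\widehat{\Pi}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dom}{\mathrm{dom}}
\DeclareMathOperator{\HT}{HT}
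\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[2]{\smallskip\noindent$\bullet$ \emph{Step #1: #2.}\ }

\title{Anabelian Geometry of Non-isotrivial Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Holzschuh, Schmidt and Stix proved that families of hyperbolic curves over a normal variety are anabelian when the ground field is sub-$p$-adic. We prove the same for non-isotrivial families over an arbitrary field of characteristic zero. Over an algebraically closed field, non-isotriviality is also necessary. Moreover, openness need not be assumed: a map of \'etale homotopy types to a non-isotrivial family comes from a unique dominant morphism unless it is trivial or cuspidal on the geometric generic fibre.
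\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\scriptsize\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Anabelian geometry without arithmetic}

In characteristic zero, anabelian theorems usually draw their strength from the Galois group of the ground field. Mochizuki's description \cite[Theorem~A]{Moc99} of the dominant morphisms to a hyperbolic curve requires a \emph{sub-$p$-adic} field, that is, a subfield of a finitely generated extension of $\Q_p$. Holzschuh, Schmidt and Stix \cite[Theorem~A]{HSS26} extended this description to families of hyperbolic curves over a normal variety $S$. They apply Mochizuki's theorem to the generic fibre and so inherit its hypothesis on the field.

A family has a second source of symmetry, the monodromy action of the geometric fundamental group of $S$. We show that this action alone suffices as soon as the fibres vary in moduli. The ground field may then be $\mathbb{C}$, for instance.

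We keep the language of \cite{HSS26}. Thus $\Pih(X)$ is the profinite \'etale homotopy type of $X$, the anima of maps $E'\to E$ over $B$ is $\Map_B(E',E)$, and $[E',E]_B$ is its set of connected components. The superscript $\pi_1\text{-op}$ selects the maps that are open on fundamental groups.

\subsection{The main result}

Let $k$ be a field of characteristic zero. Let $S$ be a connected normal scheme of finite type over $k$, with generic point $\eta$ and geometric generic point $\bar\eta$. A \emph{relative hyperbolic curve} is an $S$-scheme $X=\Xb\smallsetminus D$, where $\Xb\to S$ is smooth and proper with geometrically connected fibres of dimension one and genus $g$, the divisor $D$ is finite \'etale over $S$, and $2g-2+\deg D>0$. It is \emph{isotrivial} if $X_{\bar\eta}$ can be defined over $\bar k$.

\begin{thmABC}\label{thmA}
Let $k$ be any field of characteristic zero, let $S$ be a connected normal scheme of finite type over $k$, and let $X\to S$ be a relative hyperbolic curve.
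\begin{enumerate}[label={\upshape(\arabic*)}]
\item Suppose that $X\to S$ is not isotrivial. If $Y$ is connected and $Y\to S$ is smooth, surjective and of finite type with geometrically connected generic fibre, then
\[
\Pih\colon \Hom_S^{\dom}(Y,X)\longrightarrow [\Pih(Y),\Pih(X)]_{\Pih(S)}^{\pi_1\text{\upshape -op}}
\]
is bijective.
\item Suppose that $X\to S$ is isotrivial and that $k$ is algebraically closed. Then there is such a $Y$ for which this map is not surjective.
\end{enumerate}
\end{thmABC}

Part (1) follows from a statement in which neither openness nor the conditions on $Y\to S$ appear. A map $\varphi\colon\Pih(Y)\to\Pih(X)$ over $\Pih(S)$ sends the fundamental group of a connected component of $Y_{\bar\eta}$ to $\pi_1(X_{\bar\eta})$. We call a homomorphism to $\pi_1(X_{\bar\eta})$ \emph{essential} if its image is non-trivial and is not contained in an inertia group of a cusp. We use the same word for $\varphi$.

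\begin{thmABC}\label{thmB}
Let $k$ and $S$ be as in Theorem~\ref{thmA}, and let $X\to S$ be a non-isotrivial relative hyperbolic curve. For every connected normal scheme $Y$ which is dominant and of finite type over $S$, the map
\[
\Pih\colon \Hom_S^{\dom}(Y,X)\longrightarrow \Map^{\mathrm{ess}}_{\Pih(S)}\big(\Pih(Y),\Pih(X)\big)
\]
to the anima of essential maps is an equivalence.
\end{thmABC}

At the generic point we obtain Mochizuki's theorem for function fields with arbitrary constant field.

\begin{thmABC}\label{thmC}
Let $K/k$ be a finitely generated extension of fields of characteristic zero, and let $X$ be a hyperbolic curve over $K$ such that $X_{\bar K}$ cannot be defined over $\bar k$. For every smooth geometrically connected variety $Y$ over $K$, the map
\[
\Hom_K^{\dom}(Y,X)\longrightarrow \Hom^{\mathrm{open}}_{\Gal_K}\big(\pi_1(Y),\pi_1(X)\big)\big/\pi_1(X_{\bar K})
\]
is bijective.
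\end{thmABC}

\begin{remarks}
\begin{enumerate}[(1),leftmargin=*]
\item For sub-$p$-adic $k$, the conclusion of Theorem~\ref{thmA}(1) is \cite[Theorem~A]{HSS26}, and there it holds for isotrivial families too. By part (2), isotrivial families do need some hypothesis on $k$. We do not determine the weakest one.
\item Let $X\to S$ be proper and non-isotrivial, and let $Y$ be as in Theorem~\ref{thmA}. The sequence $\pi_1(Y_{\bar\eta})\to\pi_1(Y)\to\pi_1(S)\to 1$ is exact \cite[Lemma~8.1]{HSS26}. Hence Theorem~\ref{thmB} and Lemma~\ref{lem:maps} describe all homotopy classes:
\[
[\Pih(Y),\Pih(X)]_{\Pih(S)}=\Hom_S^{\dom}(Y,X)\ \sqcup\ [\Pih(S),\Pih(X)]_{\Pih(S)} .
\]
The second term is not geometric in general. If $k=\bar k$ and $S$ is an affine hyperbolic curve, then $\pi_1(S)$ is free of rank at least two and this term is uncountable, while $X(S)$ is finite.
\item Earlier extensions of Mochizuki's theorem to larger fields keep a $p$-adic hypothesis, see \cite[Theorem~4.12]{Moc03} for isomorphisms and \cite{Tsu26} for genus zero. So does the recent work on polycurves \cite{Car26}. The closest profinite result without arithmetic input is due to Hoshi and Mochizuki \cite{HM12}, who prove a geometric version of the Grothendieck conjecture for automorphisms of the universal curve over $\mathcal{M}_{g,n}$. For discrete fundamental groups there are related rigidity theorems of Imayoshi--Shiga \cite{IS88} and Jost--Yau \cite{JY83}, and the Hodge theoretic analogue of Mochizuki's theorem in \cite{Wan26}. Their proofs use complex analysis on universal covers and do not apply to homomorphisms between profinite completions.
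\end{enumerate}
\end{remarks}

\subsection{Outline of the proof}

Although no prime occurs in the statements, the proof is $p$-adic. All varieties involved descend to a countable field, which we embed into $\mathbb{C}_p$ for a suitable $p$. There the Hodge--Tate map $\HT$ attaches a closed algebraic differential form to every $p$-adic \'etale cohomology class, see \S\ref{sec:forms}.

In \S\ref{sec:criterion} we prove an auxiliary criterion. A homomorphism to the fundamental group of a hyperbolic curve over $\mathbb{C}_p$ comes from a morphism if it induces, through $\HT$, non-zero maps on the one-forms of all sufficiently large covers. The plan of that proof is Mochizuki's \cite{Moc99}, see also \cite{Fal98}: find line bundles of degree prime to $p$, deduce rational points, and let these points converge in the canonical embedding. We carry it out at a Berkovich point of type~4, where no Galois action is needed.

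In Mochizuki's work the compatibility with $\HT$ comes from the Galois action. Our main task, in \S\ref{sec:diagonal}, is to obtain it from the monodromy instead. Let $X\to S$ be proper. Pulling back the diagonal along $\varphi$ gives a class in $H^2(Y\times_SX,\Z_p)$, an instance of the cycle class of a section \cite{Moc99,EW09}. The associated two-form $\beta$ is the obstruction to the compatibility. The relations between the diagonals of $X\times_SX\times_SX$ force $\beta$ to be a product of one-forms that define foliations, much as in the theorem of Castelnuovo and de~Franchis, cf.\ \cite{Cat91}. As a result, $\beta$ varies along the fibres of $X$ through a map to a curve that has constant moduli. Since $X$ is not isotrivial, this map has degree at least two. On an abelian $p$-cover of $X$, the corresponding form is therefore fixed by a large group of deck transformations, and its trace is divisible by a large power of $p$. In a tower of covers this divisibility outweighs the growth of the forms, and so the obstruction vanishes.

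In \S\ref{sec:rigidity} we descend the resulting morphism to the generic point of $S$ and extend it over $Y$ by the criterion of \cite{Sti05,HSS26}.

\subsection{Notation and conventions}

All fields have characteristic zero. A \emph{variety} is a separated reduced scheme of finite type over a field; it need not be connected. We write $\pi_1$ for the \'etale fundamental group and omit base points. Homomorphisms of profinite groups are continuous. A morphism \emph{induces} a homomorphism if it does so up to conjugation.

Given a prime $p$, we put $C=\mathbb{C}_p$ and write $H^i(V)$ for \'etale cohomology with coefficients in $\Z_p$. For a rigid space this means the cohomology of $\widehat{\Z}_p$ on the pro-\'etale site. We fix a generator of $\Z_p(1)$ over $C$ and drop Tate twists.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Homotopy types of relative curves}

This section lists the results of \cite{HSS26} that we use. None of them involves a hypothesis on the ground field.

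\begin{recollection}\label{rec:HSS}
Let $S$ be a connected normal scheme of finite type over a field, let $X\to S$ be a relative hyperbolic curve, and put $\Delta=\pi_1(X_{\bar\eta})$.
\begin{enumerate}[(1),leftmargin=*]
\item For every $T\to S$ with $T$ normal and noetherian, we have $\Pih(X_T)\simeq\Pih(X)\times_{\Pih(S)}\Pih(T)$. In particular, a map $\Pih(Y)\to\Pih(X)$ over $\Pih(S)$ has a base change $\Pih(Y_T)\to\Pih(X_T)$. See \cite[Proposition~5.4, Theorem~5.6, Construction~5.8]{HSS26}.
\item The sequence $1\to\Delta\to\pi_1(X)\to\pi_1(S)\to1$ is exact, and open subgroups of $\Delta$ have trivial centraliser in $\Delta$. See \cite[Lemma~8.2, proof of Proposition~8.3]{HSS26}.
\item A point $x\in X(\eta)$ extends to a section of $X\to S$ if $x_*\colon\pi_1(\eta)\to\pi_1(X)$ factors through $\pi_1(S)$. This is a special case of \cite[Proposition~7.1]{HSS26}, which rests on \cite{Sti05}.
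\item For $Y$ as in Theorem~\ref{thmA}, a homomorphism $\pi_1(Y)\to\pi_1(X)$ over $\pi_1(S)$ is open if and only if $\pi_1(Y_{\bar\eta})\to\Delta$ is open. See \cite[Proposition~8.3]{HSS26} and its proof.
\end{enumerate}
\end{recollection}

\begin{lemma}\label{lem:maps}
Let $Y$ be connected and of finite type over $S$. The connected components of $\Map_{\Pih(S)}(\Pih(Y),\Pih(X))$ correspond to the $\Delta$-conjugacy classes of homomorphisms $\phi\colon\pi_1(Y)\to\pi_1(X)$ over $\pi_1(S)$. If the image of $\phi$ contains an open subgroup of $\Delta$, then its component is contractible.
\end{lemma}

\begin{proof}
Both $\Pih(X)\to\Pih(S)$ and $\mathrm{B}\pi_1(X)\to\mathrm{B}\pi_1(S)$ have fibre $\mathrm{B}\Delta$, by Recollection~\ref{rec:HSS}(1),(2) and because $X_{\bar\eta}$ is a $\mathrm{K}(\pi,1)$. So the first map is the pullback of the second, and the anima in question is $\Map_{\mathrm{B}\pi_1(S)}(\Pih(Y),\mathrm{B}\pi_1(X))$. By \cite[Corollary~A.22]{HSS26} it has the stated components, and the component of $\phi$ is the classifying anima of the centraliser of $\operatorname{im}(\phi)$ in $\Delta$.
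\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Differential forms attached to \'etale cohomology classes}\label{sec:forms}

We recall the Hodge--Tate map and prove that its values are bounded on discs, algebraic and closed, and non-zero for a suitable $p$-adic embedding.

\subsection{The Hodge--Tate map}

\begin{recollection}\label{rec:HT}
Let $V$ be a smooth rigid space over $C$, and let $\nu$ be the projection from its pro-\'etale site to its \'etale site. By \cite[Proposition~3.23, Lemma~3.24]{Sch13} we have $R^i\nu_*\widehat{\cO}=\bigwedge^iR^1\nu_*\widehat{\cO}=\Omega^i_V$. The inclusion $\widehat{\Z}_p\to\widehat{\cO}$ thus gives $C$-linear maps
\[
\HT\colon H^i(V)\otimes_{\Z_p}C\longrightarrow H^0(V,\Omega^i_V)
\]
with the following properties.
\begin{enumerate}[(1),leftmargin=*]
\item They commute with pullback and send cup products to wedge products.
\item The Kummer class $\kappa(e)\in H^1(V)$ of a unit $e$ satisfies $\HT(\kappa(e))=de/e$.
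\item If $V$ is a smooth proper variety, then $\HT$ is surjective in degree one.
\end{enumerate}
For (3) see \cite[\S3]{Sch13}. It goes back to Tate \cite{Tat67}, and the description by logarithmic derivatives to Coleman \cite{Col84}. For a smooth variety $V$ over $C$ we define $\HT$ through $H^i(V)\to H^i(V^{\an})$.
\end{recollection}

\begin{lemma}\label{lem:disc}
Let $D=\{|t|<\rho\}$ be an open disc over $C$ and let $a\in H^1(D)$.
\begin{enumerate}[label={\upshape(\arabic*)},leftmargin=*]
\item We have $|\HT(a)/dt|\le 1/\rho$ on $D$.
\item If $\HT(a)=0$, then $a$ vanishes on every closed disc in $D$.
\item The reduction of $a$ modulo $p^2$ vanishes on $\{|t|<|p|^4\rho\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r'<r<\rho$ lie in $|C^\times|$. The closed disc $B_r$ of radius $r$ has trivial Picard group. By Kummer theory there are units $e_i$ on $B_r$ with $e_i(0)=1$ such that $a\equiv\kappa(\prod_{i<n}e_i^{p^i})$ modulo $p^n$ for all $n$. Such units satisfy $|e_i-1|\le|t|/r$. Hence the products $\prod_{i\ge n}e_i^{p^{i-n}}$ converge on $B_{r'}$. It follows that $a|_{B_{r'}}=\kappa(e)$ for $e=\prod_{i\geq 0} e_i^{p^i}$, and $|e-1|\le|t|/r$.

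Now $\HT(a)/dt=e'/e$ is bounded by $1/r'$ on $B_{r'}$, and it vanishes only if $e=1$. Letting $r'$ tend to $\rho$ gives (1) and (2). For (3), take $r'>|p|\rho$. On the disc in question $|e-1|\leq |p|^4\rho/r<|p|^3$, so $\exp(p^{-2}\log e)$ converges and is a $p^2$-th root of $e$.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $V$ be a smooth variety over $C$ and let $a\in H^i(V)$. Then $\HT(a)$ is algebraic and closed. If $i=1$ and $\HT(a)=0$, then $a$ extends to every smooth compactification of $V$ with normal crossing boundary.
\end{lemma}

\begin{proof}
Let $\overline V$ be such a compactification, with boundary $E$. Every smooth point of $E$ has an \'etale neighbourhood $W\to\overline V$ on which $E_W$ is defined by a function $z$ and which admits a retraction $r\colon W\to E_W$. Let $a_1\in H^{i-1}(E_W)$ be the residue of $a$. By the Gysin sequence, $a=a_0+\kappa(z)\cup r^*a_1$ on $W\smallsetminus E_W$ for some $a_0\in H^i(W)$. Therefore
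\[
\HT(a)=\HT(a_0)+\frac{dz}{z}\wedge r^*\HT(a_1).
\]
So $\HT(a)$ extends to an analytic section of $\Omega^i(\log E)$ away from the singular locus of $E$. This locus has codimension at least two, so the section extends to $\overline V{}^{\an}$ by the rigid analytic Hartogs theorem \cite{Lut74}. It is algebraic by GAGA, and global logarithmic forms are closed \cite[3.2.14]{Del71}. If $i=1$ and $\HT(a)=0$, the formula shows that all residues $a_1$ vanish, and $a$ extends by purity.
\end{proof}

\subsection{The choice of an embedding}

The map $\HT$ may kill non-zero integral classes, as it does on a Mumford curve. We avoid this by varying the embedding into $C$.

\begin{lemma}\label{lem:embedding}
Let $\bar F$ be the algebraic closure of a finitely generated field, let $V$ be a smooth connected variety over $\bar F$, and let $0\ne a\in H^1(V)$. Then there is an embedding $\iota\colon\bar F\to C$ such that $\HT(a)\ne0$ on $V\otimes_\iota C$.
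\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:closed}, the class $a$ extends to a smooth compactification of $V$, whose Albanese variety we call $A$. One-forms on $A$ inject into those on $V$. So $a$ lies in the subspace $W\subseteq H^1(A,\Q_p)$ of classes killed by $\HT$ for every $\iota$. We show that $W=0$.

Define $A$ over a finitely generated field $F$ with algebraic closure $\bar F$. The group $\Gal_F$ permutes the embeddings $\iota$ and hence preserves $W$. By Faltings \cite{Fal84}, the representation $H^1(A,\Q_p)$ of $\Gal_F$ is semisimple and its endomorphisms come from $\End(A)\otimes\Q_p$. Thus $W$ is the image of some $e\in\End(A)\otimes\Q_p$. By Recollection~\ref{rec:HT}(1),(3), the element $e$ belongs to the subspace $\Lambda\subseteq\End(A)\otimes C$ of elements that annihilate $H^0(A,\Omega^1)\otimes_\iota C$ for all $\iota$. This subspace is stable under all abstract field automorphisms of $C$, so it is spanned by elements of $\End(A)$. As $\End(A)$ acts faithfully on $H^0(A,\Omega^1)$, we get $\Lambda=0$ and $W=0$.
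\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From differential forms to morphisms}\label{sec:criterion}

In this section $X$ is a hyperbolic curve and $Y$ is a smooth connected variety, both over an algebraically closed field. We consider a homomorphism $\phi\colon\pi_1(Y)\to\Delta=\pi_1(X)$ and give a criterion for it to come from a morphism.

\subsection{The tower of covers}

An open subgroup $N\subseteq\Delta$ defines a cover $X_N\to X$ with smooth compactification $\Xb_N$. Let $Y_N\to Y$ be the connected cover defined by $\phi^{-1}(N)$. For every prime $p$, we obtain a map
\[
\phi_N^*\colon H^1(\Xb_N)\longrightarrow H^1(Y_N).
\]
The letters $N,N',N''$ will always denote open \emph{normal} subgroups of $\Delta$.

Inertia groups of cusps are isomorphic to $\widehat\Z$ and have infinite index in $\Delta$. So, as $N$ shrinks, the ramification index over each cusp and the number of points above it tend to infinity, as does the genus of $\Xb_N$. Moreover, $\Xb_N$ is not hyperelliptic for small $N$. Indeed, an automorphism of order three of a hyperelliptic curve has a fixed point, and a curve of genus at least two that is dominated by a hyperelliptic curve is itself hyperelliptic.

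The next lemma is a variant of the well-known group-theoretic description of inertia groups.

\begin{lemma}\label{lem:essential}
If $\phi$ is essential, then $\phi_N^*\ne0$ for some $p$ and some $N$.
\end{lemma}

\begin{proof}
Let $H\neq 1$ be the image of $\phi$, and suppose that all $\phi_N^*$ vanish. For any open subgroup $\Gamma\subseteq\Delta$, the map $H\cap \Gamma\to\pi_1(\Xb_\Gamma)^{\ab}$ then has finite image in a torsion-free group, so it is trivial.

Let $1\ne h\in H$ generate a pro-$\ell$ group for a prime $\ell$. If $h\notin N$ and $\Gamma=\langle h\rangle N$, then $\Xb_N\to\Xb_\Gamma$ is cyclic of $\ell$-power degree and has no non-trivial \'etale subcover. Hence it is totally ramified at a cusp. Thus $h$ fixes a cusp of every $\Xb_N$. By compactness, \emph{every such $h$ lies in an inertia group}.

Fix such an $h$ and an inertia group $I$ containing it. As $\phi$ is essential, there is $\gamma\in H\smallsetminus I$. Choose $N$ such that $\Xb_N$ has at least four cusps and the cusp $c$ belonging to $I$ is moved by $\gamma$. After replacing $h$ by a power, we have $1\neq h\in N$. The image of $h\cdot \gamma h\gamma^{-1}$ in the pro-$\ell$ abelianisation of $N$ is $\lambda i_c+\lambda' i_{\gamma c}$ with $\lambda,\lambda'\ne0$. Here the $i_c$ are the standard inertia generators, whose only relation is that their sum vanishes. So this image is not a multiple of a single generator. But the pro-$\ell$ component of $h\cdot \gamma h\gamma^{-1}$ has the same image and lies in an inertia group, a contradiction.
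\end{proof}

\subsection{Points of type 4}

From now on the ground field is $C$.

\begin{recollection}\label{rec:type4}
Let $Z$ be a smooth connected curve over $C$. Since $C$ is not spherically complete, the Berkovich space $Z^{\an}$ has a point $\xi$ of type~4. Let $M=\cO_{Z^{\an},\xi}$. See \cite[\S\S2.3, 2.4, 3.6]{Ber93} and \cite{BPR13} for the following.
\begin{enumerate}[(1),leftmargin=*]
\item The point $\xi$ has a basis of neighbourhoods consisting of open discs. Measured in a coordinate $t$ on one of them, their radii are bounded below by some $r>0$. The points above $\xi$ in a finite cover of $Z$ again have type~4.
\item The ring $M$ is a henselian valued field in which $C(Z)$ is dense. An $M$-point of a variety is a germ at $\xi$ of an analytic map to that variety. If $Z'\to Z$ is finite \'etale, then the residue fields of $Z'\times_Z\Spec M$ are the local rings of $Z'^{\an}$ at the points above $\xi$.
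\item The fields $M$ and $C$ have the same value group and the same residue field.
\end{enumerate}
By (2) and (3), $\Gal_M$ is a pro-$p$ group. By (2) it is a closed subgroup of $\Gal_{C(Z)}$, so $\operatorname{Br}(M)=0$ by Tsen's theorem.
\end{recollection}

\subsection{The criterion}

\begin{proposition}\label{prop:criterion}
Over $C$, the homomorphism $\phi$ is induced by a dominant morphism $Y\to X$ if and only if the following conditions hold.
\begin{enumerate}[label={\upshape(\roman*)}]
\item For all sufficiently small $N$, there is a linear map $\psi_N\colon H^0(\Xb_N,\Omega^1)\to H^0(Y_N,\Omega^1)$ with $\psi_N\circ\HT=\HT\circ\,\phi_N^*$.
\item For some $N$, we have $\HT\circ\,\phi_N^*\ne0$.
\end{enumerate}
The morphism is then unique.
\end{proposition}

\begin{proof}
A dominant morphism that induces $\phi$ has lifts $f_N\colon Y_N\to\Xb_N$ that induce $\phi_N^*$. Then both conditions hold with $\psi_N=f_N^*$.

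Conversely, assume (i) and (ii). The maps $\psi_N$ are unique by Recollection~\ref{rec:HT}(3). Hence they are compatible with pullback in the tower and equivariant for $\Gal(Y_N/Y)\subseteq\Delta/N$. Fix $N$ so small that (i) holds for all $N'\subseteq N$, that $\psi_N\ne0$, and that $\Xb_N$ is non-hyperelliptic of genus $g\ge3$.

In Steps 1--3 we fix a morphism $Z\to Y_N$ from a smooth connected curve, and $\xi$, $M$, $t$, $r$ as in Recollection~\ref{rec:type4}. We obtain $\rho\colon\Gal_M\to\pi_1(Y_N)\to N$. For $N'\subseteq N$, let $J$ be the Jacobian of $\Xb_{N'}$ and let $M'/M$ be the finite extension with group $\rho^{-1}(N')$. Let $c$ be the composite $\Gal_{M'}\to N'\to T_pJ$.

\step{1}{$c$ is the Kummer class of a point of $J(M')$}
The field $M'$ is the local ring of $(Z\times_{Y_N}Y_{N'})^{\an}$ at a point $\xi'$ of type~4. On an open disc $D$ around $\xi'$, the map $\psi_{N'}$ defines a one-form with values in $\operatorname{Lie}J$. Write it as $du$. After shrinking $D$, the function $u$ is bounded. So $x=\exp_J(p^nu)\colon D\to J^{\an}$ is defined for large $n$. For $a\in H^1(J)=H^1(\Xb_{N'})$ we have, on $D$,
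\[
\HT(x^*a)=x^*\HT(a)=p^n\psi_{N'}(\HT(a))=\HT(p^n\phi_{N'}^*a).
\]
By Lemma~\ref{lem:disc}(2), $x^*a=p^n\phi_{N'}^*a$ near $\xi'$. This says that $x\in J(M')$ has Kummer class $p^nc$. By the Kummer sequence, $x=p^nx'$ with $x'\in J(M')$. The class of $x'$ is $c$, because $\Hom(\Gal_{M'},T_pJ)$ is torsion-free.

\step{2}{the twist ${}^\rho\Xb_{N'}$ of $\Xb_{N'}\otimes_CM$ by $\rho$ has an $M$-point}
Write $[M':M]=p^m$ and $P=\Pic^1(\Xb_{N'})$. Let $P'\to P$ be the maximal abelian \'etale cover of exponent $p^m$. It is a $J$-torsor, and $P'\to P$ is equivariant for multiplication by $p^m$ on $J$. Its restriction to $\Xb_{N'}\subset P$ is $\Xb_{N''}$, where $N''=\ker(N'\to T_pJ/p^m)$. The lifts of an automorphism of $\Xb_{N'}$ to $P'$ correspond bijectively to its lifts to $\Xb_{N''}$. Hence $N/N''$ acts on $P'$, compatibly with the action of $N/N'$ on $P$ and $J$, and $N'/N''=J[p^m]$ acts by translations.

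Twisting by $\rho$ gives torsors under ${}^\rho J$ with $[{}^\rho P]=p^m[{}^\rho P']$ in $H^1(M,{}^\rho J)$. The restriction of $[{}^\rho P']$ to $M'$ is the image of $c$ under $H^1(M',J[p^m])\to H^1(M',J)$, which vanishes by Step~1. By corestriction, $p^m[{}^\rho P']=0$. So ${}^\rho P=\Pic^1({}^\rho\Xb_{N'})$ has an $M$-point. Since $\operatorname{Br}(M)=0$, the curve ${}^\rho\Xb_{N'}$ has a divisor of degree one. All its closed points have $p$-power degree, so one of them is rational.

\step{3}{$\psi_N$ preserves the equations of the canonical curve}
For $n\geq 1$, apply Step~2 to $N'=\ker(N\to\pi_1(\Xb_N)^{\ab}/p^n)$. The image $x_n\in\Xb_N(M)$ of the resulting point pulls the torsor $\Xb_{N'}\to\Xb_N$ back to the torsor defined by $\rho$. Thus, for $a\in H^1(\Xb_N)$, the class $x_n^*a-\phi_N^*a$ is divisible by $p^n$ on some open disc around $\xi$. For $\omega=\HT(a)$, Lemma~\ref{lem:disc}(1) gives
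\[
\big|\big(x_n^*\omega-\psi_N(\omega)\big)/dt\big|(\xi)\le|p|^n/r .
\]
By linearity, $x_n^*\omega/dt$ tends to $\psi_N(\omega)/dt$ in $M$ for every $\omega\in H^0(\Xb_N,\Omega^1)$.

Let $\omega_1,\dots,\omega_g$ be a basis of this space, and let $F$ be a homogeneous polynomial with $F(\omega_1,\dots,\omega_g)=0$ on $\Xb_N$. In the limit, the symmetric differential $F(\psi_N\omega_1,\dots,\psi_N\omega_g)$ on $Z$ vanishes at $\xi$. It is algebraic and $C(Z)\subseteq M$, so it vanishes on $Z$. Every tangent vector of $Y_N$ is tangent to such a curve $Z$. Hence it vanishes on $Y_N$.

\step{4}{construction of the morphism}
By Step~3, the dual of $\psi_N$ maps each tangent space of $Y_N$ linearly into the cone over the canonical curve $\Xb_N\subset\mathbb{P}^{g-1}$. This curve contains no line and $\psi_N\ne0$, so the image has dimension one at a general point. We obtain a rational map $f_N\colon Y_N\dashrightarrow\Xb_N$. It is a morphism, as $Y_N$ is smooth and $\Xb_N$ embeds into an abelian variety. By construction, the $f_N$ are equivariant and compatible as $N$ shrinks. They descend to one morphism $f\colon Y\to\Xb$.

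Suppose that $f$ is constant. Then $\Gal(Y_{N'}/Y)$ has a fixed point on $\Xb_{N'}$ for all $N'\subseteq N$. For the groups $N'$ of Step~3, the group $N/N'$ acts freely on $\Xb_{N'}$, so $\phi^{-1}(N)=\phi^{-1}(N')$. This gives $\phi_N^*=0$, a contradiction. Hence $f$ is dominant.

If $x$ is a cusp of $\Xb$, then the multiplicities of the divisor $f^*x$ are divisible by the ramification index of $\Xb_N$ over $x$, because $Y_N\to Y$ is \'etale. These indices are unbounded, so $f^*x=0$. Thus $f$ maps $Y$ to $X$. The equivariant maps $f_N\colon Y_N\to X_N$ show that $f_*$ and $\phi$ are conjugate modulo every small $N$. By compactness they are conjugate.

Finally, for any dominant morphism inducing $\phi$ we have $\psi_N=f_N^*$, and Step~4 recovers $f_N$ from $f_N^*$. This proves uniqueness.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The class of the diagonal in a non-isotrivial family}\label{sec:diagonal}

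We now show that condition (i) of Proposition~\ref{prop:criterion} is automatic in a non-isotrivial family.

\begin{theorem}\label{thm:HT}
Let $S$ be a smooth connected curve over $C$, and let $X\to S$ be a proper non-isotrivial relative hyperbolic curve. Let $Y$ be a variety that is smooth over $S$, and let $\varphi\colon\Pih(Y)\to\Pih(X)$ be any map over $\Pih(S)$. Then, for every $s\in S(C)$, there is a linear map $\psi\colon H^0(X_s,\Omega^1)\to H^0(Y_s,\Omega^1)$ with $\psi\circ\HT=\HT\circ\,\varphi_s^*$.
\end{theorem}

The proof takes up the whole section. We must show that $\HT(\varphi_s^*a)=0$ for all $a\in H^1(X_s)\otimes C$ with $\HT(a)=0$. This can be tested on tangent vectors of $Y_s$. Each non-zero one is tangent to a locally closed surface in $Y$ that is smooth over $S$. \emph{We may and will assume that $Y\to S$ has relative dimension one.}

Let $g$ be the genus of the fibres of $X$. Let $L$ be an algebraic closure of $C(S)$. Choose a non-constant $w\in C(S)$, and let $\partial=d/dw$ be the corresponding derivation of $L$. For a smooth proper curve over $L$, the Kodaira--Spencer class is the obstruction to extending $\partial$ to a derivation of its structure sheaf. This class is non-zero for $X_L$, since $X$ is not isotrivial. For a finite \'etale cover $V\to X_L$, the pullback $H^1(X_L,T_{X_L})\to H^1(V,T_V)$ is injective and respects these classes. Therefore
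\begin{equation}\label{eq:KS}
\text{$\partial$ does not extend to the structure sheaf of any connected finite \'etale cover of $X_L$.}
\end{equation}

\subsection{The obstruction form}

\begin{construction}\label{constr:beta}
Let $\delta\in H^2(X\times_SX)$ be the cycle class of the diagonal. It vanishes on a dense open subset, so $\HT(\delta)=0$.

Let $T$ be a smooth variety over $C$ with a morphism to $S$. By Recollection~\ref{rec:HSS}(1), two maps $u_1,u_2\colon\Pih(T)\to\Pih(X)$ over $\Pih(S)$ define a map $(u_1,u_2)\colon\Pih(T)\to\Pih(X\times_SX)$. We put
\[
\beta(u_1,u_2)=\HT\big((u_1,u_2)^*\delta\big)\in H^0(T,\Omega^2_{T/C}).
\]
This form is algebraic and closed by Lemma~\ref{lem:closed}, and compatible with pullback in $T$. It vanishes if $u_1$ and $u_2$ come from morphisms.

On $X\times_SX\times_SX$, any two of the three partial diagonals meet transversally in the small diagonal. So $\delta_{12}\delta_{13}=\delta_{12}\delta_{23}=\delta_{13}\delta_{23}$. For three maps $u_1,u_2,u_3$ we deduce
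\begin{equation}\label{eq:relation}
\beta(u_1,u_2)\wedge\beta(u_1,u_3)=\beta(u_1,u_2)\wedge\beta(u_2,u_3)=\beta(u_1,u_3)\wedge\beta(u_2,u_3).
\end{equation}

On $T=Y\times_SX$ we write $\beta=\beta(\varphi\circ\mathrm{pr}_Y,\mathrm{pr}_X)$. We denote by $b$ its image in $\Omega^2_{T/S}=\Omega^1_{Y/S}\boxtimes\Omega^1_{X/S}$, and by $b_s$ the restriction of $b$ to $Y_s\times X_s$.
\end{construction}

The middle K\"unneth component of the diagonal of $X_s$ is $\sum_i a_i\otimes a_i'$ for two bases $(a_i)$ and $(a_i')$ of $H^1(X_s)$. Curves carry no two-forms, so the other components do not contribute to $b_s$, and
\begin{equation}\label{eq:kunneth}
b_s=\sum_{i=1}^{2g}\HT(\varphi_s^*a_i)\boxtimes\HT(a_i').
\end{equation}

\begin{lemma}\label{lem:obstruction}
If $b_s=0$, then the conclusion of Theorem~\ref{thm:HT} holds at $s$.
\end{lemma}

\begin{proof}
Write $\sum_i a_i\otimes\HT(a_i')=\sum_{j=1}^g c_j\otimes\omega_j$, where $(\omega_j)$ is a basis of $H^0(X_s,\Omega^1)$. Since $\HT$ is surjective, the $c_j\in H^1(X_s)\otimes C$ are linearly independent. From $\HT(\delta)=0$ we get $\HT(c_j)=0$. So the $c_j$ form a basis of $\ker(\HT)$. By \eqref{eq:kunneth}, $b_s=0$ means that $\HT(\varphi_s^*c_j)=0$ for all $j$.
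\end{proof}

\subsection{A foliation}

Let $U\subseteq H^0(X_L,\Omega^1_{X_L/L})$ be the smallest $L$-subspace such that $b$ lies in $H^0(Y_L,\Omega^1_{Y_L/L})\otimes_LU$. We have $U=0$ if and only if $b=0$. A derivation $v$ of the function field $L(X)$ that extends $\partial$ acts on $\Omega^1_{L(X)/L}$ by the Lie derivative $\cL_v$.

\begin{lemma}\label{lem:foliation}
If $\dim_LU\ge2$, then $\partial$ extends to a derivation $v$ of $L(X)$ with $\cL_v(U)\subseteq U$.
\end{lemma}

\begin{proof}
Discard the components of $Y_L$ over which $b$ vanishes. Let $Y^0$ be a dense affine open subset of the rest, with an \'etale coordinate $t$. We will shrink $Y^0$ freely. Choose $z\in L(X)\smallsetminus L$. As a form over $C$,
\[
\beta=A\,dt\wedge dz+Q\,dw\wedge dz+B\,dt\wedge dw,\qquad A,B,Q\in\cO(Y^0)\otimes_LL(X).
\]
For $y\in Y^0(L)$, let $A_y,B_y\in L(X)$ be the values at $y$. We may assume that $A_y\ne0$ for all $y$. The forms $A_y\,dz$ span $U$.

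\step{1}{$Q/A$ depends only on the point of $Y^0$}
Apply \eqref{eq:relation} on $Y\times_SX\times_SX$, with $u_1$ given by $\varphi$ and with $u_2,u_3$ the two projections to $X$. Since $\beta(u_2,u_3)=0$, the wedge product of the two pullbacks of $\beta$ vanishes. In coordinates this reads
\[
A(y,x_1)Q(y,x_2)=A(y,x_2)Q(y,x_1).
\]
So $q=Q/A$ is a rational function on $Y^0$, which we may assume to be regular. With $\theta=dt+q\,dw$ we get
\[
\beta=\theta\wedge(A\,dz+B\,dw).
\]

\step{2}{$B/A$ depends only on the point of $X_L$}
Apply \eqref{eq:relation} on $Y\times_SY\times_SX$, with $u_1,u_2$ given by $\varphi$ on the two copies of $Y$ and with $u_3$ the projection to $X$. Let $\beta_i$ and $\theta_i$ be the pullbacks of $\beta$ and $\theta$ that use the $i$-th copy. The form $\sigma=\beta(u_1,u_2)$ comes from $Y\times_SY$, and
\[
\beta_1\wedge\beta_2=\sigma\wedge\beta_1=\sigma\wedge\beta_2 .
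\]
The variety $Y\times_SY$ has dimension three. Hence $\sigma\wedge\theta_i=R_i\,\theta_1\wedge\theta_2\wedge dw$ with regular functions $R_i$ on $Y^0\times_LY^0$. Comparing the coefficients of $\theta_1\wedge\theta_2\wedge dw\wedge dz$ gives, for all $y_1,y_2\in Y^0(L)$,
\[
A_{y_1}B_{y_2}-A_{y_2}B_{y_1}=R_1(y_1,y_2)\,A_{y_1}=R_2(y_1,y_2)\,A_{y_2}.
\]
The $R_i(y_1,y_2)$ lie in $L$. If $A_{y_1}$ and $A_{y_2}$ are linearly independent over $L$, then all three terms vanish, and $B_{y_1}/A_{y_1}=B_{y_2}/A_{y_2}$. If they are proportional, we compare both with a third $A_{y_3}$ that is not proportional to them; it exists because $\dim U\ge2$. Thus $h=B/A$ lies in $L(X)$, and
\[
\beta=A\,(dt+q\,dw)\wedge(dz+h\,dw).
\]

\step{3}{the derivation}
The vector field $\zeta=\partial_w-q\,\partial_t-h\,\partial_z$ has zero contraction with $\beta$. As $\beta$ is closed, Cartan's formula gives $\cL_\zeta\beta=0$. By Steps 1 and 2, $\zeta$ restricts to a derivation $v'$ of $\cO(Y^0)$ and to a derivation $v$ of $L(X)$, both extending $\partial$. Write $b=\sum_i\alpha_i\otimes\omega_i$, where $(\omega_i)$ is a basis of $U$. The forms $\alpha_i$ on $Y^0$ are linearly independent over $L$, by the minimality of $U$. Reducing $\cL_\zeta\beta=0$ modulo $dw$ gives
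\[
\sum_i\cL_{v'}\alpha_i\otimes\omega_i+\sum_i\alpha_i\otimes\cL_v\omega_i=0 .
\]
Modulo $U$ in the second factor only the second sum remains. Hence $\cL_v\omega_i\in U$ for all $i$.
\end{proof}

\subsection{Abelian covers}

\begin{construction}\label{constr:cover}
Let $\Delta$ be the fundamental group of a geometric fibre of $X\to S$. Let $\Delta'$ be the kernel of $\Delta\to G=\Delta^{\ab}/p^2\cong(\Z/p^2)^{2g}$. Some open normal subgroup of $\pi_1(X)/\Delta'$ meets the finite normal subgroup $G$ trivially. So, after replacing $S$ by a connected finite \'etale cover, there is a $G$-torsor $X'\to X$ whose fibres over $S$ are connected. By \eqref{eq:KS}, the family $X'\to S$ is not isotrivial.

The composite of $\varphi$ with the classifying map $\Pih(X)\to\mathrm{B}G$ defines a $G$-torsor $Y'\to Y$. On the fibres over $\mathrm{B}G$ we obtain a $G$-equivariant map $\varphi'\colon\Pih(Y')\to\Pih(X')$ above $\varphi$, cf.\ \cite[Proposition~3.1]{HSS26}. Let $b'$ and $U'$ be attached to $\varphi'$ as $b$ and $U$ are to $\varphi$.
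\end{construction}

The preimage in $X'\times_SX'$ of the diagonal of $X$ is the disjoint union of the graphs of the elements of $G$. Hence, on $Y'\times_SX'$,
\begin{equation}\label{eq:trace}
b=\sum_{\gamma\in G}(1\times\gamma)^*b' .
\end{equation}
The diagonal of $X'$ is invariant under the diagonal action of $G$, and so is $b'$. Therefore $U'$ is stable under $G$, and \eqref{eq:trace} shows that $U\subseteq U'$.

\begin{proposition}\label{prop:invariance}
If $b\ne0$, then there is a subgroup $G_0\subseteq G$ of order at least $p^{g-2}$ such that $(1\times\gamma)^*b'=b'$ for all $\gamma\in G_0$.
\end{proposition}

\begin{proof}
We need such a subgroup that acts trivially on $U'$. If $\dim U'=1$, then $U'=U$ and we take $G_0=G$. So assume $\dim U'\ge2$. Let $Z'$ be the normalisation of the image of $X'_L$ under the map to projective space defined by $U'$. Then $G$ acts on the curve $Z'$, and we let $G_0$ be the kernel of this action. It acts on $U'$ by scalars. These scalars are trivial, since $G$ fixes the non-zero subspace $U$. It remains to bound the index of $G_0$. Put $Z=Z'/G$, and let $d$ be the degree of the induced map $X_L\to Z$.

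\step{1}{$d\ge2$}
Lemma~\ref{lem:foliation}, applied to $\varphi'$, gives a derivation $v$ of $L(X')$ extending $\partial$ with $\cL_v(U')\subseteq U'$. For a basis $(\omega_j)$ of $U'$ we have
\[
v\Big(\frac{\omega_j}{\omega_i}\Big)=\frac{\cL_v\omega_j}{\omega_i}-\frac{\omega_j}{\omega_i}\cdot\frac{\cL_v\omega_i}{\omega_i}.
\]
So, for each $i$, the derivation $v$ preserves the $L$-algebra generated by the $\omega_j/\omega_i$. By Seidenberg's theorem \cite{Sei66}, a derivation of a noetherian domain containing $\Q$ preserves its integral closure. The spectra of these integral closures cover $Z'$. Hence $v$ extends $\partial$ to the structure sheaf of $Z'$. If $d=1$, then $Z'$ lies between $X'_L$ and $X_L$ and is \'etale over $X_L$. This contradicts \eqref{eq:KS}.

\step{2}{counting}
The cover $Z'\to Z$ is abelian with group $G/G_0$, which is killed by $p^2$. Let $g_Z$ be the genus of $Z$, and let $e_1,\dots,e_n\in\{p,p^2\}$ be the ramification indices over its branch points. Then
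\[
\#(G/G_0)\le p^{4g_Z}\,e_1\cdots e_n .
\]
Since $X'_L\to X_L$ is \'etale, every ramification index of $X_L\to Z$ over the $i$-th branch point is divisible by $e_i$. The Riemann--Hurwitz formula gives $2g-2\ge d\,\big(2g_Z-2+\sum_i(1-1/e_i)\big)$. With $d\ge2$ we obtain
\[
2g_Z+\sum_i(1-1/e_i)\le g+1 .
\]
For $e\in\{p,p^2\}$ we have $\log_pe\le\frac83(1-1/e)$. Thus $\log_p\#(G/G_0)\le\frac83(g+1)$, and
\[
\log_p\#G_0\ \ge\ 4g-\tfrac83(g+1)\ =\ \tfrac43(g-2)\ \ge\ g-2. \qedhere
\]
\end{proof}

\subsection{Vanishing of the obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:HT}]
By Lemma~\ref{lem:obstruction}, it suffices to show that $b_s$ vanishes at every point $(y,x)\in Y_s(C)\times X_s(C)$. Choose open discs $\{|t|<1\}\subset Y_s^{\an}$ and $\{|z|<1\}\subset X_s^{\an}$ centred at $y$ and $x$.

Iterate Construction~\ref{constr:cover}, each time lifting $s$ to the new base curve. On the fibres over $s$ we obtain towers of \'etale covers
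\[
\cdots\to X_2\to X_1\to X_0=X_s\qquad\text{and}\qquad\cdots\to Y_2\to Y_1\to Y_0=Y_s,
\]
and forms $b_n$ on $Y_n\times X_n$ with $b_0=b_s$. The genus $g_n$ of $X_n$ tends to infinity. Let $\mu_n$ be the maximum of $|b_n/(dt\boxtimes dz)|$ over the points of $Y_n\times X_n$ above $(y,x)$.

Each step of either tower is defined by reductions modulo $p^2$ of classes with coefficients in $\Z_p$. By Lemma~\ref{lem:disc}(3) and induction, $Y_n$ and $X_n$ split completely over the discs of radius $|p|^{4n}$ around $y$ and $x$. We apply Lemma~\ref{lem:disc}(1) on the sheets over these discs to both factors in formula \eqref{eq:kunneth} for $b_n$. This gives
\[
\mu_n\le|p|^{-8n}.
\]
On the other hand,
\[
\mu_n\le|p|^{g_n-2}\,\mu_{n+1}.
\]
This is clear if $b_n=0$. Otherwise Proposition~\ref{prop:invariance} applies, and \eqref{eq:trace} expresses $b_n$ as $\#G_0$ times a sum of translates of $b_{n+1}$, where $\#G_0$ is divisible by $p^{g_n-2}$. Together the two estimates yield
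\[
\mu_0\le|p|^{\sum_{i<n}(g_i-10)}\qquad\text{for all }n .
\]
The right hand side tends to zero, so $\mu_0=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity of non-isotrivial families}\label{sec:rigidity}

We return to an arbitrary ground field $k$. We first construct the morphism on the generic fibre and then prove the theorems of the introduction.

\subsection{The generic fibre}

Let $X$ be a hyperbolic curve and $Y$ a smooth connected variety over an algebraically closed field. We call a homomorphism $\pi_1(Y)\to\pi_1(X)$ \emph{algebraic} if it is induced by a dominant morphism over some algebraically closed extension field. Fundamental groups do not change under such extensions, and any two extensions embed into a third. So this property can be checked over any algebraically closed field of definition of $X$ and $Y$.

\begin{lemma}\label{lem:descent}
Let $X$ be a hyperbolic curve and $Y$ a smooth geometrically connected variety over a field $K$. Let $\phi\colon\pi_1(Y)\to\pi_1(X)$ be a homomorphism over $\Gal_K$ whose restriction $\bar\phi\colon\pi_1(Y_{\bar K})\to\Delta=\pi_1(X_{\bar K})$ is algebraic. Then there is a unique dominant $K$-morphism $f\colon Y\to X$ such that $f_*$ is $\Delta$-conjugate to $\phi$.
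\end{lemma}

\begin{proof}
Let $f\colon Y_E\to X_E$ be dominant and induce $\bar\phi$, where $E\supseteq\bar K$ is algebraically closed. Any two such morphisms descend to a countable algebraically closed field, which embeds into $C$. So $f$ is unique by Proposition~\ref{prop:criterion}. The conjugacy class of $\bar\phi$ is invariant under $\Gal_K$, because $\bar\phi$ extends to $\phi$. By uniqueness, $f$ is invariant under $\Aut(E/K)$, and hence defined over $K$.

After conjugation, $f_*$ and $\phi$ agree on the normal subgroup $\pi_1(Y_{\bar K})$. For $\gamma\in\pi_1(Y)$, the element $f_*(\gamma)^{-1}\phi(\gamma)\in\Delta$ then centralises the image of $\bar\phi$. This image is open since $f$ is dominant. So the element is trivial by Recollection~\ref{rec:HSS}(2).
\end{proof}

\begin{theorem}\label{thm:generic}
Let $S$ be a connected normal scheme of finite type over $k$, and let $X\to S$ be a non-isotrivial relative hyperbolic curve. Let $Y$ be a connected variety, smooth over $S$ with geometrically connected generic fibre. Let $\phi\colon\pi_1(Y)\to\pi_1(X)$ be a homomorphism over $\pi_1(S)$. If the induced map $\bar\phi\colon\pi_1(Y_{\bar\eta})\to\Delta=\pi_1(X_{\bar\eta})$ is essential, then it is algebraic.
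\end{theorem}

\begin{proof}
We may replace $k$ by $\bar k$, and $S$ by a smooth affine open subset of a component of $S_{\bar k}$. The varieties then descend, with the same fundamental groups, to the algebraic closure of a finitely generated subfield. So we may assume that $k$ is such a field. The same is then true of $\bar K=\kappa(\bar\eta)$.

We use the notation of \S\ref{sec:criterion} for $\bar\phi$. By Lemma~\ref{lem:essential}, there is a prime $p$ such that some $\bar\phi_N^*$ is non-zero. By Lemma~\ref{lem:embedding}, there is an embedding $\iota\colon\bar K\to C=\mathbb{C}_p$ for which condition (ii) of Proposition~\ref{prop:criterion} holds. It remains to verify condition (i) for this $\iota$.

Let $N$ be so small that $\Xb_N$ has genus at least two and is ramified over every cusp. Then $\Xb_N$ cannot be defined over $k$. Otherwise its automorphisms would be defined over $k$ as well, and so would the quotient by $\Delta/N$ and its branch locus, hence $X_{\bar\eta}$.

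Choose an open subgroup $\Gamma\subseteq\pi_1(X)$ with $\Gamma\cap\Delta=N$. Let $X'\to X$, $S'\to S$ and $Y'\to Y$ be the covers defined by $\Gamma$, by its image in $\pi_1(S)$, and by $\phi^{-1}(\Gamma)$. After shrinking $S$, the map $X'\to S'$ is a relative hyperbolic curve. Its compactification $\Xb{}'\to S'$ has geometric generic fibre $\Xb_N$ and is therefore not isotrivial. The map $Y'\to S'$ is smooth, and $Y_N$ is a component of its geometric generic fibre.

Extend scalars along $\iota|_k$. By Lemma~\ref{lem:maps}, the composite $\pi_1(Y')\to\Gamma\to\pi_1(\Xb{}')$ defines a map $\varphi\colon\Pih(Y'_C)\to\Pih(\Xb{}'_C)$ over $\Pih(S'_C)$. The embedding $\iota$ defines a point $s\in S'(C)$, and $\varphi_s^*$ restricts to $\bar\phi_N^*$ on the component $Y_N\otimes_\iota C$ of $Y'_s$. Choose a point of $S'(C)$ over which the fibre of $\Xb{}'$ is not isomorphic to $\Xb{}'_s$. Join it to $s$ by an irreducible curve in $S'_C$, and let $T$ be the normalisation of this curve. Theorem~\ref{thm:HT}, applied to the base change of $\varphi$ to $T$, provides the required map $\psi_N$.
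\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $S_1$ be the normalisation of $S$ in the algebraic closure of $\kappa(\eta)$ inside the function field of $Y$. As $Y$ is normal, $Y\to S$ factors through $S_1$. By Recollection~\ref{rec:HSS}(1), neither side of the assertion changes if we replace $X/S$ by $X_{S_1}/S_1$. So we may assume that $Y_{\bar\eta}$ is irreducible.

A dominant morphism is open on the fundamental groups of the geometric generic fibres. Hence it gives an essential map, whose component is contractible by Lemma~\ref{lem:maps}. It remains to show that every essential homotopy class comes from exactly one dominant morphism.

Represent the class by $\phi\colon\pi_1(Y)\to\pi_1(X)$, and let $Y^0\subseteq Y$ be a dense affine open subset that is smooth over $S$. By Recollection~\ref{rec:HSS}(2) we have $\pi_1(X_\eta)=\pi_1(X)\times_{\pi_1(S)}\pi_1(\eta)$. So $\phi$ defines a homomorphism $\pi_1(Y^0_\eta)\to\pi_1(X_\eta)$ over $\pi_1(\eta)$. By Theorem~\ref{thm:generic} and Lemma~\ref{lem:descent}, it is induced by a unique dominant morphism $f\colon Y^0_\eta\to X_\eta$. This already proves uniqueness.

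View $f$ as a point of the generic fibre of the relative hyperbolic curve $X\times_SY\to Y$. Its map to
\[
\pi_1(X\times_SY)=\pi_1(X)\times_{\pi_1(S)}\pi_1(Y)
\]
factors through $\pi_1(Y)$, by a conjugate of $(\phi,\mathrm{id})$. By Recollection~\ref{rec:HSS}(3), $f$ extends to an $S$-morphism $Y\to X$. The extension induces $\phi$ up to $\Delta$-conjugacy, because $\pi_1(Y^0_\eta)\to\pi_1(Y)$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
(1) By Recollection~\ref{rec:HSS}(4), dominant morphisms give $\pi_1$-open maps, and $\pi_1$-open maps are essential. So the assertion follows from Theorem~\ref{thmB}.

(2) Let $X_0$ be a curve over $k$ whose base change is $X_{\bar\eta}$. The scheme of isomorphisms between the relative hyperbolic curves $X_0\times S$ and $X$ is finite and unramified over $S$. Since $S$ is normal, a component $T$ that dominates $S$ is \'etale over $S$. It is Galois with a group $G\subseteq\Aut(X_0)$, and $X=(X_0\times T)/G$.

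Let $V\subseteq X_0$ be a dense affine $G$-stable open subset on which $G$ acts freely. Let $Y_0$ be the complement of one orbit in $V$, and put $Y=(Y_0\times T)/G$. This is a relative hyperbolic curve over $S$. With $\Gamma_X=\pi_1([X_0/G])$ and $\Gamma_Y=\pi_1(Y_0/G)$ we have
\[
\pi_1(X)=\Gamma_X\times_G\pi_1(S)\qquad\text{and}\qquad\pi_1(Y)=\Gamma_Y\times_G\pi_1(S).
\]
The group $\Gamma_Y$ is free profinite, with a basis that contains an inertia generator $\tau$ at the removed point. The natural surjection $\Gamma_Y\to\Gamma_X$ kills $\tau$, so the images of the other basis elements generate $\Gamma_X$. Keep these images, and send $\tau$ to an arbitrary element of $\Delta=\ker(\Gamma_X\to G)$. This gives infinitely many surjections $\Gamma_Y\to\Gamma_X$ over $G$. No two of them are $\Delta$-conjugate, since $\Delta$ has trivial centre. The same holds for the resulting surjections $\pi_1(Y)\to\pi_1(X)$ over $\pi_1(S)$. By Lemma~\ref{lem:maps}, there are infinitely many $\pi_1$-open homotopy classes. But by the theorem of de~Franchis there are only finitely many dominant morphisms between the hyperbolic curves $Y_{\bar\eta}$ and $X_{\bar\eta}$.
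\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\phi\colon\pi_1(Y)\to\pi_1(X)$ be open and over $\Gal_K$. Its restriction $\bar\phi$ to the geometric fundamental groups is open too. By Lemma~\ref{lem:descent} it suffices to show that $\bar\phi$ is algebraic. For this we may replace $K$ by a finite extension and assume that $Y$ has a $K$-point.

Choose a smooth $k$-variety $S$ with function field $K$ over which $X$ extends to a relative hyperbolic curve $\mathcal X$. After shrinking $S$, the variety $Y$ extends to the complement $\mathcal Y$ of a relative normal crossing divisor in a smooth proper $S$-scheme, and $\mathcal Y\to S$ has a section. In this situation $\pi_1(Y_{\bar K})\to\pi_1(\mathcal Y)$ is injective \cite[XIII, 4.3, 4.4]{SGA1}. Hence the kernel $R$ of the surjection $\pi_1(Y)\to\pi_1(\mathcal Y)$ meets $\pi_1(Y_{\bar K})$ trivially. Both subgroups are normal, so they commute. The image of $R$ in $\pi_1(\mathcal X)$ therefore lies in $\pi_1(X_{\bar K})$ and centralises the image of $\bar\phi$. By Recollection~\ref{rec:HSS}(2) it is trivial. Thus $\phi$ descends to a homomorphism $\pi_1(\mathcal Y)\to\pi_1(\mathcal X)$ over $\pi_1(S)$, and Theorem~\ref{thm:generic} applies.
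\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
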